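# Deletion codes below the coefficient 2t − 1: two deletions with redundancy (8/3 + ε) log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed alphabet and every $\varepsilon>0$, we construct codes correcting two insertions, deletions or substitutions with redundancy $(8/3+\varepsilon)\log n$. For every fixed $t\ge3$, we correct $t$ such errors with redundancy $(2t-1-1/(2t)!)\log n$. Encoding and decoding are deterministic and take polynomial time. The best previous leading coefficients were $2t-1$ for existence and $2t$ for explicit codes, even for binary deletions. This answers En Gad's question of whether $2t-1$ is optimal: it is not, for any $t\ge2$ and any fixed alphabet.

## 1. Introduction

Fix $\Sigma=\{0,\dots,b-1\}$ with $b\ge2$. Logarithms are to base $b$, and redundancy is counted in symbols. An *edit* is an insertion, deletion or substitution, and $\operatorname{ed}$ denotes edit distance. A code corrects $t$ edits exactly when distinct codewords have distance greater than $2t$. Such a code also corrects $t$ deletions.

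### Previous results

For fixed $t$, Levenshtein [12] showed that the optimal redundancy for $t$ deletions lies between $t\log n-O(1)$ and $2t\log n+O(1)$. Alon, Bourla, Graham, He and Kravitz [1] improved the upper bound by $\log\log n$. In September 2026, En Gad [7] gave the first improvement of the leading coefficient for $t\ge2$: codes correcting $t$ edits exist with redundancy $(2t-1)\log n+O(\log\log n)$.

On the explicit side, Guruswami and Håstad [11] reached coefficient $4$ for two binary deletions. Coefficient $2t$ for all $t$ was reached in 2026 by Bui, Wang, Hagiwara and Vu [4], by Gabrys, Singhvi and Yaakobi [9], and by Xie and Chen [15].

These papers leave two problems open.

1. Is the coefficient $2t-1$ optimal? En Gad [7] notes that this is open even for binary codes.
2. Can it be attained with deterministic polynomial-time encoding and decoding? Xie and Chen [15] pose this as the next goal.

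### New result

We settle both problems. Put $\gamma_2=1/3$. For $t\ge3$, put $\gamma_t=1/(2t\mu)$, where $\mu$ is the least prime greater than $(2t-2)!$. Bertrand's postulate gives $\gamma_t>1/(2t)!$.

**Theorem 1.** *Fix $b\ge2$, $t\ge2$ and $\varepsilon>0$. For all large $n$, there is a code over $\Sigma$ that encodes $n$ symbols, corrects $t$ edits, and has redundancy at most*
$$(2t-1-\gamma_t+\varepsilon)\log n .$$
*Encoding and decoding are deterministic and take time polynomial in $n$.*

The leading coefficients compare as follows.

| | Lower bound | Previous, explicit | Previous, existence | This paper, explicit |
|---|---|---|---|---|
| $t=2$ | $2$ | $4$ | $3$ | $8/3+\varepsilon$ |
| $t\ge3$ | $t$ | $2t$ | $2t-1$ | $2t-1-1/(2t)!$ |

In particular, there are binary two-deletion codes of length $n$ and size $2^n/n^{8/3+o(1)}$. We do not determine the optimal coefficient. Our encoder is not systematic, and the exponent of its running time is large and depends on $\varepsilon$.

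### Approach and credit

We follow the plan that Grishin and Zabokritskiy [10] use over growing alphabets, which builds on the colouring framework of [13]. Algebraic checks separate most confusable pairs. The remaining pairs form a sparse graph, which is coloured by a function computable at a single word.

Here is an outline for $t=2$, ignoring factors $n^{O(\varepsilon)}$. Cut the word at markers into $M=n^{2/3}$ blocks of length about $W=n^{1/3}$. Give each block a label computed from its first few symbols. Compress the blocks with a given label to one element of $\mathbb F_q$, where $q\approx W$. Now apply a linear code of Hamming distance five, length about $q^2$ and redundancy six. Its syndrome has $n^2$ values. Together with a hash having $W^2$ values, it separates all confusable pairs whose edits preserve the block structure.

A check of negligible size forces every other confusable pair to have at least two edits near actual or potential markers. A given block then takes part in only $M^3W^2=n^{8/3}$ such changes. If the checks have slightly more values than this, the surviving changes split into groups of bounded size. A constant number of colours then separates them.

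Hashing substring counts, and exploiting linear independence of their differences, come from En Gad [7]. Lemma 8 is a variant of his argument. Cutting at markers and pseudorandom masking appear in [3, 5]. Storing message symbols in the choice of a seed comes from [4, 15]. The linear codes of Lemma 3 are not new. Our contribution is to carry their advantage over to edit distance, although edits can create and destroy blocks.

### Conventions

Put $k=2t$ and $\gamma=\gamma_t$, and fix a rational $\eta$ with $0<\eta<\gamma/10$. Constants may depend on $b,t,\eta$. The notation $\tilde O$ hides powers of $\log n$, and $n$ is always large.

We describe edits by alignments and use two standard facts. Removing a common prefix or suffix does not change edit distance. Prefixes of equal length of two strings at distance $d$ have distance at most $2d$, and the same holds for suffixes.

## 2. Two tools

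### 2.1 A colouring lemma

A *system* on a finite ordered set is a family $\mathcal N$ of pairs $(P,P')$ of distinct nonempty subsets, closed under swapping. Sets $S,S'$ are *adjacent* if some $(P,P')\in\mathcal N$ satisfies
$$P\subseteq S,\qquad P'\subseteq S',\qquad S\setminus P=S'\setminus P'.$$

The *closure* $\operatorname{cl}(S)$ is the least $Y\supseteq S$ such that $(P,P')\in\mathcal N$ and $P\subseteq Y$ imply $P'\subseteq Y$. Its *difference vectors* are the vectors $1_P-1_{P'}$ with $(P,P')\in\mathcal N$ and $P\subseteq\operatorname{cl}(S)$. Call $S$ *$\Delta$-sparse* if $|\operatorname{cl}(S)|\le n^2$ and each element lies in the support of at most $\Delta$ distinct difference vectors.

**Lemma 2.** *There is a map $\chi$ from the $\Delta$-sparse sets to $\mathbb Z_{\Delta+1}$ that gives adjacent sets different values. It is computable in polynomial time from $S$, its closure and the difference vectors.*

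*Proof.* We use Varshamov's greedy argument [14]. Define $f:\operatorname{cl}(S)\to\mathbb Z_{\Delta+1}$ in increasing order. At an element $\tau$, take the least value that makes $f\cdot v\ne0$ for every difference vector $v$ whose support ends at $\tau$. Each such vector forbids one value, so a choice exists. Put $\chi(S)=\sum_{\tau\in S}f(\tau)$.

If $S,S'$ are adjacent, each lies in the closure of the other. They therefore have the same closure and the same $f$. Hence $\chi(S)-\chi(S')=f\cdot(1_P-1_{P'})\ne0$. ∎

### 2.2 Parity-check columns

We need vectors $u_a$ in an $\mathbb F_q$-space $A$, indexed by *labels* $a$, with two properties.

* **(C1)** Any $k$ of the vectors are linearly independent.
* **(C2)** Given $j\le k-2$, nonzero $c_1,\dots,c_j\in\mathbb F_q$ and $y\in A$, at most $(k-2)!$ tuples of distinct labels satisfy $\sum_i c_iu_{a_i}=y$.

Part (a) below comes from the arcs of Fisher, Hirschfeld and Thas [8]; compare Cooperstein [6]. Part (b) is the construction of Yekhanin and Dumer [16]. We prove both.

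**Lemma 3.** *Such vectors exist in the following cases.*

*(a) $k=4$ and $q$ is a power of $3$, with $q^2-q$ labels and $\dim A=6$.*

*(b) $\mathbb F_q$ has characteristic greater than $k$ and $\mu>(k-2)!$ is prime, with $q^\mu$ labels and $\dim A=1+(k-2)\mu+\lceil\mu/(k-1)\rceil$.*

*Proof.* (a) Let $H\le\mathbb F_{q^6}^*$ have order $q^2-q+1$. Then $x^{q^3}=x^{-1}$ on $H$. Also $H\cap\mathbb F_{q^2}=\{1\}$, because $\gcd(q^2-q+1,q^2-1)=1$.

Any three distinct elements of $H$ are independent over $\mathbb F_{q^2}$. Otherwise, after scaling, $1-c_1x_1=c_2x_2$ with $x_1,x_2\in H\setminus\{1\}$ and $c_1,c_2\in\mathbb F_{q^2}^*$. Multiplying this equation by its $q^3$-th power gives
$$(1-c_1x_1)(1-c_1^q/x_1)=c_2^{q+1}.$$
So $x_1$ has degree at most two over $\mathbb F_{q^2}$. Its degree divides three, so $x_1\in\mathbb F_{q^2}$, a contradiction.

Put $u_x=x^{q+1}-1\in\mathbb F_{q^6}$ for $x\in H\setminus\{1\}$. Suppose $\sum_{i\le4}c_iu_{x_i}=0$ with distinct $x_i$ and $c_i\in\mathbb F_q$. Set $x_5=1$ and $c_5=-\sum_{i\le4}c_i$. Then
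$$\sum_{i\le5}c_i=\sum_{i\le5}c_ix_i^{q+1}=0.$$
If $\alpha$ is even and $\beta$ is odd, the function $x^{q^\alpha+q^\beta}$ on $H$ is either $1$ or a Frobenius conjugate of $x^{q+1}$. Every $\mathbb F_{q^2}$-linear form on $\mathbb F_{q^6}$ is a combination of $x,x^{q^2},x^{q^4}$. Thus any two such forms satisfy
$$\sum_{i\le5}c_iL_1(x_i)L_2(x_i)^q=0.$$
Fix $i$ and split the other four points into two pairs. Choose $L_1,L_2$ whose kernels are spanned by these pairs. Neither vanishes at $x_i$, so $c_i=0$. This proves (C1), which implies (C2) when $k=4$.

(b) Split the $\mu$ coordinates of $x\in\mathbb F_{q^\mu}$ into groups of $k-1$, padding with zeros. Apply the norm of $\mathbb F_{q^{k-1}}/\mathbb F_q$ to each group. The resulting map $\operatorname{Nm}$ is homogeneous of degree $k-1$ over $\mathbb F_q$ and vanishes only at zero. Put
$$u_x=(1,x,\dots,x^{k-2},\operatorname{Nm}(x)).$$

For $j\le k-2$, the system $\sum_{i\le j}c_ix_i^r=y_r$, $1\le r\le j$, has nonzero Jacobian wherever the $x_i$ are distinct. By Bézout's theorem it has at most $j!$ such solutions. This proves (C2).

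Suppose $\sum_{i\le k}c_iu_{x_i}=0$ is a nontrivial relation. By Vandermonde, all $c_i$ are nonzero. Put $d=x_2-x_1$ and $y_i=(x_i-x_1)/d$. Then $y_1=0$, $y_2=1$, and $\sum_i c_iy_i^r=0$ for $0\le r\le k-2$. By the preceding bound, the Frobenius orbit of $(y_3,\dots,y_k)$ has at most $(k-2)!$ elements. Its size divides $\mu$, so all $y_i$ lie in $\mathbb F_q$. Expanding in powers of $y_i$ gives
$$0=\sum_i c_i\operatorname{Nm}(x_1+y_id)=\operatorname{Nm}(d)\sum_i c_iy_i^{k-1}.$$
Both factors are nonzero, the second by Vandermonde. This contradiction proves (C1). ∎

### 2.3 Parameters

Put
$$W=\lceil n^\gamma\rceil,\qquad M=\lceil n^{1+2\eta}/W\rceil,\qquad r_0=\lceil2/\eta\rceil,\qquad r_1=\lceil(r_0+2)/\eta\rceil.$$
Choose an odd prime $p$, a field size $q$, an integer $e_1$ and a label set $\Lambda$ as follows.

| | $p$ | $q$ is the least power of $p$ that is at least | $e_1$ | $\Lambda$ |
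|---|---|---|---|---|
| $t=2$ | $3$ | $Wn^{2\eta}$ | $2$ | $q^2/3$ labels from Lemma 3(a) |
| $t\ge3$ | least prime above $k$ | $W^k$ | $k$ | all labels from Lemma 3(b) |

Let $\Delta_1=p^{r_1}$. Write $\mathbb F_q=G_1\oplus G_0$ as $\mathbb F_p$-spaces, with $|G_0|=p\Delta_1$. Then
$$|\Lambda|\ge Mn^\eta,\qquad |G_1|\ge W^{e_1-1}n^\eta. \tag{1}$$
Put $\Gamma=\max(1,M^{k-1}/|A|)$. Let $G_2$ be the smallest $\mathbb F_p$-space with
$$|G_2|\ge\Gamma\,W^{k-2}n^{4\eta}. \tag{2}$$

For $t=2$, we have $|A|=\Theta(n^{2+12\eta})$ and $\Gamma=1$. For $t\ge3$, we have $q^\mu=\Theta(n)$ and $|A|=O(n^{k-3/2})$, whereas $M^{k-1}\ge n^{k-1-1/\mu}$. In that case $\Gamma|A|=M^{k-1}$. In both cases,
$$|A|\,|G_2|=O\big(n^{k-1-\gamma+4k\eta}\big). \tag{3}$$

## 3. Cutting words into blocks

### 3.1 Regular words

Put $\ell_0=\lceil3\log n\rceil$, $\ell=10k\ell_0$ and $m=\lfloor\log(Wn^{-\eta/2})\rfloor$.

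* A *window* is a substring of length $\ell$.
* A *marker* is an occurrence of $10^m1$.
* An *anchor* is a string of length $\ell$ that starts with a marker and contains no other marker.
* A *quiet* string has length $m-k$ and at most $k$ nonzero symbols.

Two occurrences of anchors overlap in at most $m+1\le\ell_0$ symbols.

A word $z\in\Sigma^{3n}$ is *regular* if it has the following properties.

* **(R1)** Its substrings of length $\ell_0$ are distinct.
* **(R2)** Any two non-overlapping substrings with lengths in $[\ell_0,\ell]$ have distance greater than $\log\log n$.
* **(R3)** Every substring of length $W$ contains an anchor.
* **(R4)** Every substring of length $2W$ has at most $n^\eta$ occurrences of quiet strings.

**Lemma 4.** *There is a constant $D$ with the following property. If every set of at most $D\log n$ coordinates of a random $z$ is within statistical distance $n^{-D}$ of uniform, then $z$ is regular with probability $1-o(1)$.*

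*Proof.* First let $z$ be uniform. Two given substrings of length $\ell_0$ agree with probability $b^{-\ell_0}\le n^{-3}$, even if they overlap. A string of length at most $\ell$ has $n^{o(1)}$ strings within distance $\log\log n$. Union bounds give (R1) and (R2).

Put $j=\lceil6/\eta\rceil$. A window is an anchor with probability at least $b^{-m-3}$. The number of anchors among $\lfloor W/\ell\rfloor$ disjoint windows has mean $\nu\ge n^{\eta/3}$ and $2j$-th central moment $O(\nu^j)$. It is therefore zero with probability $O(n^{-2})$. This gives (R3).

For (R4), split the starting positions in a given substring into classes modulo $m$. In each class, the number of quiet strings is a sum of independent indicators with mean $\tilde O(n^{\eta/2})$. Its $j$-th moment is $\tilde O(n^{\eta j/2})$, so it exceeds $n^\eta/m$ with probability $\tilde O(n^{-3})$.

Each estimate uses polynomially many terms with polynomially bounded coefficients. Each term depends on $O(\log n)$ coordinates. The estimates therefore persist for large enough $D$. ∎

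A *block* is a string with length in $(\ell,2W]$ such that:

* its first and last windows are anchors, called its *head* and *tail*, and it contains no other anchor;
* its substrings of length $\ell_0$ are distinct;
* it has at most $n^\eta$ occurrences of quiet strings.

The *signature* $\operatorname{sig}(B)$ consists of the head of $B$ and the number of markers in $B$.

Consecutive anchors of a regular word $z$ delimit blocks. Let $X(z)$ be the set of these blocks. Their heads are distinct by (R1), and $|X(z)|\le M$ by (R4).

A *chain* is a nonempty sequence of blocks in which each tail equals the next head. We identify it with the string obtained by overlapping these anchors. Every substring of length at most $\ell$ of a chain lies in one of its blocks. In particular, the string determines the blocks. A position in a chain is *hot* if it is within $4\ell$ of a quiet substring of that chain.

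### 3.2 A small check on the block structure

The *skeleton* of a string is the list of its markers, each annotated with the anchor starting there, if there is one.

Greedily colour $\Sigma^\ell$ by a map $\varphi$ into $\{1,\dots,\kappa\}$, where $\kappa=O(\ell^2)$, so that distinct strings at distance at most two get different colours. Define
$$\Psi(z)=\Big(\#\text{markers}\bmod3,\ \sum_{\text{anchor occurrences }\omega}\varphi(\omega)\bmod(\kappa+1)\Big).$$
This depends only on the skeleton.

**Lemma 5.** *A single edit that changes the skeleton changes $\Psi$.*

*Proof.* View a string as its nonzero symbols and the possibly empty runs of zeros around them. Markers correspond to runs of length $m$ flanked by two ones.

Suppose $\Psi$ is unchanged. An edit changes the number of markers by at most two, so that number is unchanged. Up to swapping the two strings, there are three kinds of edit.

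1. The length of a run changes by one. The run cannot be a marker in both strings, so it is a marker in neither.
2. One nonzero symbol replaces another. One of these symbols is not $1$. The two adjacent runs are then not markers in one string, and hence not in the other.
3. An inserted or substituted nonzero symbol splits a run. Either no marker is involved, or both the run and one of its pieces are markers. In the latter case, the edit inserts a $1$ next to a flanking $1$.

Thus the markers correspond in order, and their zeros are untouched. Consider the last marker whose zeros precede the edit. If there is none, the skeleton is unchanged. Later markers begin identical suffixes in the two strings. The window at an earlier marker is unchanged unless it reaches past this last marker, in which case it is an anchor in neither string.

So at most one annotation changes. Either an anchor appears or disappears, or it is replaced by an anchor at distance at most two. Each possibility changes the second component of $\Psi$. ∎

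### 3.3 Rules

A pair of chains is *clean* if both are single blocks with the same signature. Otherwise it is *dirty*.

A *rule* is a list of at most $k$ pairs of chains $(U_i,U_i')$ with the following properties. Here $P$ and $P'$ denote the sets of blocks on the left and right sides.

* **(U1)** Each side has at most $3k$ blocks, with distinct heads, and $P\cap P'=\varnothing$.
* **(U2)** There is at least one dirty pair, and there are at most $k-2$ clean pairs. Each dirty pair contains a block whose signature does not occur on the other side of the rule.
* **(U3)** The left chains can be turned into the corresponding right chains by at most $k$ edits in total, at least two of them at hot positions. The same holds from right to left.

Swapping the sides of a rule gives a rule. The left chains have $O(W)$ positions, of which $\tilde O(n^\eta)$ are hot. Hence
$$\text{given its left chains, a rule has }\tilde O(W^{k-2}n^{2\eta})\text{ possible right sides.} \tag{4}$$

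Call two distinct regular words *close* if they have the same first $n$ symbols, the same last $n$ symbols, and distance at most $k$.

**Lemma 6.** *Let $z,z'$ be close, with $\Psi(z)=\Psi(z')$. Then $X(z)\setminus X(z')$ and $X(z')\setminus X(z)$ can be partitioned into chains $U_i$ and $U_i'$, respectively, with $1\le\sum_i\operatorname{ed}(U_i,U_i')\le k$, so that one of the following holds.*

*(a) All pairs $(U_i,U_i')$ are clean.*

*(b) The pairs form a rule, and the clean pairs have total distance at most $k-2$.*

*Proof.* Take an optimal alignment that matches the first $n$ and last $n$ symbols identically. Let $\omega$ be an anchor occurring in both words. Its occurrence in $z$, without its first and last $\ell_0$ symbols, is disjoint from all other anchors. This part has length at least $(k+1)\ell_0$, so it contains $\ell_0$ consecutive symbols aligned without edits. By (R1), these are aligned with the same symbols of $\omega$ in $z'$. Cut the alignment there.

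The common anchors thus occur in the same order. Consecutive common anchors delimit chains $U$ in $z$ and $U'$ in $z'$. The piece between their cuts extends by matches to an alignment of $U$ with $U'$. By (R3), all edits lie in these pieces.

Discard the pairs with $U=U'$. The remaining pairs consist of exactly the blocks in the two set differences, since a common block has two common anchors and so forms a discarded pair.

An interior anchor of a remaining chain is not common, so it contains an edit. An edit lies in at most two anchors on each side. This gives (U1). A dirty pair either has an interior anchor, or consists of two blocks with the same head and different signatures. This gives the last assertion of (U2).

Suppose there is a dirty pair. Then the skeletons of $z$ and $z'$ differ. Apply to $z$, one at a time, only the edits in dirty pairs. This replaces the dirty chains. Since clean pairs have equal signatures and equal tails, the result has the skeleton of $z'$. By Lemma 5, some edit in this sequence changes $\Psi$. Since $\Psi(z)=\Psi(z')$, at least two do. So the clean pairs have at most $k-2$ edits, which completes (U2).

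An edit that changes the skeleton is within $\ell$ of a marker in the string just before or just after that edit. The zeros of this marker come from a substring of $z$ of length at least $m-k$ with at most $k$ nonzero symbols. So in $z$ the edit is within $2\ell$ of a quiet substring. If that substring is not contained in the edit's chain, the edit is within $4\ell$ of the zeros of the chain's first or last marker. In either case the position is hot. By symmetry, (U3) follows. ∎

## 4. Hashing the contents of blocks

A *tile* is a pair in $\Sigma^\ell\times\Sigma^\ell$. Its first component is its *head*. For a block $B$, put
$$T(B)=\{(\text{head of }B,\ v):v\text{ is a window of }B\}.$$
This set determines $B$: start at the head and follow the unique overlaps of length $\ell-1$. For a set $K$ of blocks with distinct heads, $T(K)$ is the disjoint union of their tile sets.

We use four tables, each of polynomial size:
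$$\lambda:\Sigma^\ell\to\Lambda,\qquad g:\{\text{signatures}\}\to A,\qquad h_i:\{\text{tiles}\}\to G_i\quad(i=1,2).$$
Until Section 7, all probabilities refer to independent uniform entries. Extend $h_i$ to sets of tiles by summation.

The label of a block is the value of $\lambda$ at its head. For a set $K$ of blocks, let $K_a$ be those with label $a$. We call the sets $X(z)_a$ the *classes* of $z$.

A *patch* is a triple $(\omega,v,v')$ with $\omega\in\Sigma^\ell$, $\ell\le|v|,|v'|\le5k\ell$ and $\operatorname{ed}(v,v')\le k$. A nonempty list of patches defines a pair $(Q,Q')$. The set $Q$ contains the tiles $(\omega,\text{window of }v)$ from all its patches, and $Q'$ is defined likewise from the strings $v'$.

For $e\le k$ and a table $h$ on tiles, let $\mathcal N(e,h)$ be the system of pairs $(Q,Q')$ that arise from at most $e$ patches and satisfy $Q\ne Q'$ and $h(Q)=h(Q')$.

Let $K,K'$ be sets of blocks, each with distinct heads, and with the same set of heads. Their *distance* is the sum of the edit distances between blocks with the same head.

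**Lemma 7.** *If $K\ne K'$ have distance at most $e$ and $h(T(K))=h(T(K'))$, then $T(K)$ and $T(K')$ are adjacent in $\mathcal N(e,h)$.*

*Proof.* Align corresponding blocks optimally, and mark every column within $2\ell$ columns of an edit. Each maximal marked interval gives a patch, so there are at most $e$ patches.

A window not contained in a marked interval spans an unmarked column. It therefore spans no edit, and is matched to an equal window of the other block with the same property. The windows of a block are distinct, so $T(K)\setminus Q=T(K')\setminus Q'$. It follows that $Q\ne Q'$ and $h(Q)=h(Q')$. ∎

**Lemma 8.** *Fix a set $K$ of at most $r_0$ blocks with distinct heads. Let $h$ be a uniformly random table with values in an $\mathbb F_p$-space $G$, where $|G|\ge W^{e-1}n^\eta$. Then $T(K)$ is $\Delta_1$-sparse in $\mathcal N(e,h)$, except with probability $\tilde O(n^{-r_0-1})$.*

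*Proof.* Write $r=r_1$. Let $Z$ consist of the tiles $(\omega,v)$ such that $\omega$ is the head of some $B\in K$ and $v$ is within distance $2kr$ of a window of $B$. Then $|Z|=\tilde O(W)$.

Given $\omega$ and either half of $v$, there are $\tilde O(1)$ possibilities for $(\omega,v)\in Z$. Indeed, there are $\tilde O(1)$ strings within distance $2kr$ of that half, and each occurs at most once in $B$. Extending by at most half a window at a time, we see that one tile determines a patch up to $\tilde O(1)$ choices, provided its left tiles lie in $Z$. So a given tile belongs to $Q$ for at most $\tilde O(W^{e-1})$ lists with $Q\subseteq Z$.

An *obstruction* is a sequence of $r$ lists of at most $e$ patches such that:

* every $Q_i$ lies in $Z$;
* each $Q_i$ with $i>1$ meets $Q_{i-1}\cup Q'_{i-1}$;
* the vectors $1_{Q_i}-1_{Q_i'}$ are independent over $\mathbb F_p$.

There are $\tilde O(W^{1+(e-1)r})$ obstructions. Each has all its pairs in $\mathcal N(e,h)$ with probability $|G|^{-r}$. The probability that some obstruction does so is $\tilde O(n^{1-\eta r})=\tilde O(n^{-r_0-1})$. Assume that none does.

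Compute the closure in rounds $Y_0=T(K)\subseteq Y_1\subseteq\cdots$. In a patch, each window of $v'$ is within distance $2k$ of a window of $v$. Hence $Y_r\subseteq Z$.

If $Y_r\ne Y_{r-1}$, trace a new tile backwards through the rounds. This gives pairs with $Q_i\subseteq Y_{i-1}$, and tiles $\tau_i\in Q_i'\setminus Y_{i-1}$ with $\tau_i\in Q_{i+1}$ for $i<r$. The tiles $\tau_i$ show that the vectors are independent, so we have an obstruction. Thus the closure lies in $Z$.

Finally, suppose a tile lies in more than $p^r$ difference vectors. These remain distinct modulo the odd prime $p$, so $r$ of them are independent. Orient their pairs to put the tile on the left. This is again an obstruction. ∎

Fix a regular $z$. By (1), some class has more than $r_0$ blocks with probability at most $M^{r_0+1}/|\Lambda|^{r_0}=o(1)$. Apply Lemma 8 to all $O(n^{r_0})$ subsets of $X(z)$ of size at most $r_0$. By (1) and (2), the following holds with probability $1-o(1)$.

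* **(G1)** For every class $K$, the set $T(K)$ is $\Delta_1$-sparse in $\mathcal N(e_1,h_1)$. If $t=2$, it is also $\Delta_1$-sparse in $\mathcal N(4,(h_1,h_2))$.

Let $\chi_1,\chi_2$ be the colourings of these two systems from Lemma 2. Identify the values of $\chi_1$ with a subset of $G_0$. Define the *weight* of a class by
$$w(K)=h_1(T(K))+\chi_1(T(K))\in G_1\oplus G_0=\mathbb F_q .$$
For classes satisfying (G1), Lemmas 2 and 7 give
$$K\ne K'\text{ at distance at most }e_1\quad\Longrightarrow\quad w(K)\ne w(K'). \tag{5}$$

## 5. Changes to the block structure are sparse

For a rule with sides $P,P'$, put $\delta_a=h_1(T(P_a))-h_1(T(P'_a))$. Call the rule *neutral* if $h_2(T(P))=h_2(T(P'))$ and there are coefficients $c_a\in\mathbb F_q$, one for each label occurring in the rule, such that:

* **(N1)** $c_a\in\delta_a+G_0$;
* **(N2)** $c_a\ne0$ unless $a$ labels a block in a dirty pair;
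* **(N3)** $\displaystyle\sum_a c_au_a+\sum_{B\in P}g(\operatorname{sig}B)-\sum_{B\in P'}g(\operatorname{sig}B)=0$.

Condition (N1) allows every possible change of $\chi_1$. Neutrality therefore depends only on the rule and the tables, and not on the other blocks of a word. The pairs $(P,P')$ of neutral rules form a system $\mathcal N_*$ on the set of all blocks.

Put $s_0=\lceil1/\eta\rceil$, $N=12ks_0p^{s_0}$ and $\Delta_2=3^N$. These are constants.

**Proposition 9.** *For each regular $z$, the following holds with probability $1-o(1)$.*

* **(G2)** *The set $X=X(z)$ is $\Delta_2$-sparse in $\mathcal N_*$.*

*Proof.* The *vector* of a rule is $1_{T(P)}-1_{T(P')}$, taken over $\mathbb F_p$. Since tiles determine blocks, (U1) gives two facts. The vector and $P$ determine $P'$. Also, for every head occurring in the rule, the vector is nonzero on some tile with that head.

A *witness* is a sequence of at most $6kN$ rules such that:

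1. every left block lies in $X$ or is a right block of an earlier rule;
2. the rules are connected under the relation of sharing a block;
3. their vectors have rank $s\ge s_0$.

The set of witnesses depends only on $z$.

**Step 1: if (G2) fails, some witness consists of neutral rules.**

Start with $Y=X$, partitioned into singletons. While possible, choose a neutral rule with $P\subseteq Y$ for which $P\cup P'$ is not contained in one part. Add its new blocks to $Y$ as singletons, and merge all parts meeting $P\cup P'$.

After each step, every part contains a block of $X$. If no part ever has more than $N$ blocks, the process ends with $Y=\operatorname{cl}(X)$ and $|Y|\le NM\le n^2$. Each difference vector is then supported in one part, so (G2) holds.

Otherwise, consider the first part with more than $N$ blocks. It has at most $6kN$ blocks, so it was formed by fewer than $6kN$ rules. These rules satisfy conditions 1 and 2. Let $V$ be the span of their vectors, and let $s=\dim V$.

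At most $6ks$ heads occur, since each occurs in a rule belonging to a fixed basis of $V$. Fix a head $\omega$, and let $V_\omega$ be the projection of $V$ onto the tiles with that head. By induction along the sequence, each block $B$ with head $\omega$ has $1_{T(B)}$ in $V_\omega$ or in $1_{T(B_\omega)}+V_\omega$. Here $B_\omega$ is the block of $X$ with that head, if it exists. So there are at most $12ksp^s$ blocks. Since there are more than $N$, we get $s>s_0$.

**Step 2: locating a witness in $z$.**

Number the blocks of $z$ in order. Let $I$ be the set of indices of those that appear on a left side in the witness. Split $I$ wherever consecutive indices differ by at least three. For each resulting group, call the substring of $z$ from its first block through its last block a *site*. Different sites do not overlap.

By (R2), a string of length $\ell/2$ can be within distance $6k^2N$ of substrings of at most one site.

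We claim that each pair $(U,U')$ in the $i$-th rule has a site with the following property: every substring of $U$ or $U'$ of length at most $\ell-ki$ is within distance $ki$ of a substring of that site.

We use induction on $i$. Each block of $U$ has the property, with $i-1$ in place of $i$, for some site. Consecutive blocks share an anchor, so their sites agree by the uniqueness just noted. Every substring of $U$ of length at most $\ell$ lies in a block, so $U$ has the property with $i-1$. Finally, a substring of $U'$ of length at most $\ell-ki$ is within distance $k$ of a substring of $U$ of length at most $\ell-k(i-1)$. This proves the claim.

Each pair thus belongs to a unique site, and every site has a pair. By the same uniqueness, pairs at different sites have no anchor in common.

**Step 3: counting witnesses.**

Consider witnesses with $L$ sites and rank $s$. Since $|I|=O(1)$, there are $O(M^L)$ choices for $I$. Now choose the rules in order. Each has $O(1)$ choices of left chains, because only $O(1)$ blocks are available.

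Exactly $s$ rules have a vector outside the span of the earlier vectors. For these, use (4). Each other rule has $O(1)$ possible vectors, and hence $O(1)$ possible right sides. The number of witnesses is therefore
$$\tilde O\big(M^L(W^{k-2}n^{2\eta})^s\big). \tag{6}$$

**Step 4: the probability that all rules of a fixed witness are neutral.**

The conditions on $h_2$ hold with probability $|G_2|^{-s}$. They are independent of the remaining conditions. Fix $h_1$ arbitrarily.

Reorder the rules so that each after the first shares a site with an earlier one. A rule *opens* the sites that it is the first to use. When a site is opened, reveal $\lambda$ and $g$ on all heads and signatures of blocks in its pairs. By Step 2, none of these entries was revealed before.

A rule that opens a site has a head occurring in no earlier rule. The vectors of these rules are therefore independent, so at most $s$ rules open sites.

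Consider a rule that opens $j\ge1$ sites. We have $j\le k$ for the first rule and $j\le k-1$ for every other. We bound the probability that coefficients satisfying (N1)–(N3) exist, conditional on all earlier entries.

*Case A: some dirty pair lies at a new site.* By (U1) and (U2), some signature at that site occurs exactly once in (N3). Condition on all other entries. By (N1), there are $O(1)$ choices of coefficients. Each prescribes the value of $g$ at this signature. The probability is
$$O(1/|A|)=O(\Gamma M^{-(k-1)}).$$
The first rule is always in this case.

*Case B: all pairs at new sites are clean.* Let their heads be $\omega_1,\dots,\omega_{j'}$, where $j\le j'\le k-2$. Their labels are independent and uniform. Let $\Lambda_0$ be the set of labels of the other blocks of the rule, which is already known.

There are $O(1)$ patterns specifying which labels $\lambda(\omega_i)$ equal each other and which equal given elements of $\Lambda_0$. A pattern determines the quantities $\delta_a$, and so leaves $O(1)$ choices of coefficients. The coefficients at labels outside $\Lambda_0$ are nonzero by (N2). The signatures of clean pairs cancel in (N3), so that equation prescribes $\sum_{a\notin\Lambda_0}c_au_a$.

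By (C2), only $O(1)$ tuples of labels qualify. The probability is $O(|\Lambda|^{-j'})=O(M^{-j})$.

Thus each opening rule contributes $O(\Gamma M^{-j})$, with an extra factor $M$ for the first. The values of $j$ sum to $L$. All rules are therefore neutral with probability
$$O\big(M^{1-L}(\Gamma/|G_2|)^s\big). \tag{7}$$

Multiply (6) by (7) and use (2). There are $O(1)$ values of $L$ and $s$, and $s\ge s_0$. The expected number of witnesses consisting of neutral rules is $\tilde O(Mn^{-2\eta s_0})=o(1)$. Step 1 completes the proof. ∎

## 6. The sketch

Fix the tables. Call $z$ *good* if it is regular and satisfies (G1) and (G2). Let $\chi_*$ be the colouring of $\mathcal N_*$ from Lemma 2. For a good word with $X=X(z)$, the *sketch* $\operatorname{Sk}(z)$ consists of
$$\Psi(z),\qquad F(z)=\sum_{a\in\Lambda}w(X_a)u_a+\sum_{B\in X}g(\operatorname{sig}B),\qquad h_2(T(X)),\qquad \chi_*(X).$$
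For $t=2$, it also contains $\sum_a\chi_2(T(X_a))\in\mathbb Z_{\Delta_1+1}$. The sketch takes $\tilde O(|A||G_2|)$ values.

**Proposition 10.** *Close good words have different sketches.*

*Proof.* Suppose $z,z'$ are close and good and have equal sketches. Write $X=X(z)$ and $X'=X(z')$, and put $c_a=w(X_a)-w(X'_a)$. Apply Lemma 6.

In case (a), the two words have the same signatures. Between one and $k$ classes change, and their distances sum to at most $k$. Equality of $F$ gives $\sum_a c_au_a=0$, so all $c_a$ vanish by (C1). By (5), every changed class has distance greater than $e_1$. For $t\ge3$, this is impossible.

For $t=2$, it means that exactly one class changes, with distance at most four. Its $h_1$-value is unchanged because its weight is unchanged. Its $h_2$-value is unchanged because $h_2(T(X))=h_2(T(X'))$. By Lemmas 7 and 2, its $\chi_2$-value changes. So the last component of the sketch changes, a contradiction.

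In case (b), we have a rule with $P=X\setminus X'$ and $P'=X'\setminus X$. We check that it is neutral with the coefficients $c_a$.

The $h_2$ condition and (N3) follow from equality of the sketches, since classes whose labels do not occur in the rule are unchanged. Condition (N1) follows from the definition of $w$. If a label occurs only in clean pairs, its class changes with distance at most $k-2\le e_1$. So (5) gives (N2).

Thus $X$ and $X'$ are adjacent in $\mathcal N_*$. Lemma 2 gives $\chi_*(X)\ne\chi_*(X')$, a contradiction. ∎

Goodness can be tested, and the sketch computed, in polynomial time. There are polynomially many lists of patches. Given at most $n^2$ blocks, all rules with left side among them can be listed by trying all bounded lists of chains and all choices of at most $k$ edits. Neutrality is checked by trying $O(1)$ tuples of coefficients. Compute each closure by iteration, rejecting if its size exceeds $n^2$, and then apply Lemma 2.

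## 7. Proof of Theorem 1

### Short seeds

We use the powering construction of Alon, Goldreich, Håstad and Peralta [2]. For a prime $\pi$ and uniform $\alpha,\beta\in\mathbb F_{\pi^d}$, consider
$$\big(\operatorname{Tr}(\alpha\beta^i)\big)_{0\le i<J}\in\mathbb F_\pi^J .$$
A nonzero linear functional of this vector equals $\operatorname{Tr}(\alpha f(\beta))$, where $f$ is a nonzero polynomial of degree less than $J$. For fixed $\beta$, it is uniform unless $f(\beta)=0$. Hence any $j$ linear functionals have joint distribution within $\pi^jJ/\pi^d$ of their distribution on a uniform vector.

For $J=n^{O(1)}$ and $j=O(\log n)$, a sample space of polynomial size therefore achieves any prescribed inverse-polynomial error. We use this twice.

*The mask.* Identify $\Sigma$ with the additive group of a product of prime fields. Taking an independent sample for each factor gives a random mask in $\Sigma^{3n}$. By Lemma 4, its sum with any fixed word is regular with probability $1-o(1)$.

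*The tables.* Since $|\Lambda|$ is a power of $p$, we may write all four tables as one vector over $\mathbb F_p$ of polynomial length. Fix a regular $z$. We bounded the failure probabilities of (G1) and (G2) by union bounds over three kinds of events:

* some specified $r_0+1$ heads have equal labels;
* all vectors of a specified obstruction hash to zero;
* all rules of a specified witness are neutral.

These families of events depend only on $z$ and have polynomial size. Each event is determined by $O(\log n)$ linear functionals of the tables. The bounds therefore remain $o(1)$ for tables drawn from a sufficiently large sample space of polynomial size.

Let $\mathcal S$ be the product of the two sample spaces, in a fixed order. Then $|\mathcal S|=n^{O(1)}$. For every word in $\Sigma^{3n}$, at least half the seeds make the masked word good for the tables of that seed.

### Encoding

We recover the cost of the seed as in [4, 15]. Put $n_0=\lfloor\log(|\mathcal S|/2)\rfloor$. Split the message into $y\in\Sigma^{n-n_0}$ and an integer $j\in\{1,\dots,b^{n_0}\}$. For $\sigma\in\mathcal S$, put
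$$z(y,\sigma)=(0^n\,y\,0^{n+n_0})+\operatorname{mask}_\sigma .$$
Test all seeds, and let $\sigma$ be the $j$-th one for which this word is good. Let $x$ be the substring of $z=z(y,\sigma)$ in the positions occupied by $y$. The codeword is
$$x\,\Vert\,E\big(\sigma,\operatorname{Sk}(z)\big).$$

Here $E$ encodes pairs of a seed and a sketch value into words of one fixed length, with pairwise distance greater than $2k$. There are polynomially many such pairs, so this length is $O(\log n)$. A ball of radius $2k$ at that length has size $\tilde O(1)$. The greedy algorithm therefore constructs $E$ in polynomial time, with redundancy $O(\log\log n)$.

### Correctness

Suppose two codewords have distance at most $k$. Their $E$-suffixes have distance at most $2k$, so they are equal. The seeds and sketches thus agree.

Removing the common suffix gives $\operatorname{ed}(x,x')\le k$. The words $z,z'$ are obtained from $x,x'$ by adding the same prefix and suffix, each of length at least $n$. They are good for the same tables. Proposition 10 forces $z=z'$, and hence $y=y'$. The common seed then determines the same rank $j$, so the messages agree.

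The code therefore corrects $t$ edits.

### Decoding

List the $O(n^t)$ words of the code length within distance $t$ of the received word. For each, try to invert $E$ on the suffix, remove the mask, compute the rank of the seed, and re-encode. Exactly one listed word is a codeword. Output its message. All steps take polynomial time.

### Redundancy

By (3), the redundancy is
$$\log|\mathcal S|-n_0+\log(|A||G_2|)+O(\log\log n)\le(k-1-\gamma+4k\eta)\log n+O(\log\log n).$$
Choosing $\eta<\varepsilon/(5k)$ proves Theorem 1. ∎
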